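\documentclass[10pt]{article}
\usepackage[textwidth=16cm,textheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Oa}{\mathcal O}
\newcommand{\Za}{\mathcal Z}
\newcommand{\Da}{\mathcal D}
\newcommand{\X}{\mathfrak X}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
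\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\id}{id}

\title{Quantisation of twisted character varieties of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Let $G$ be a simply connected simple group and $\Sigma$ a closed oriented surface with an $\Out(G)$-bundle. We prove that factorisation homology of $\Rep_q(G)$ yields a flat quantisation of the twisted character variety of $\Sigma$. Flatness holds at $q=1$ and at every $q$ which is not a root of unity, and all these specialisations are Noetherian domains. This removes the boundary hypothesis from the quantisation theorem of Keller and M\"uller.

For the torus we identify the quantisation with the invariants of a folded Weyl group in a quantum torus. For trivial bundles, our results prove the quantum Levasseur--Stafford isomorphism conjectured by Gunningham, Jordan and Vazirani for all such $G$, and answer a question of Baseilhac, Faitg and Roche.
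\end{abstract}

\tableofcontents

\section{Introduction}

This paper carries the quantisation of flat twisted bundles by Keller and M\"uller~\cite{KM} over to surfaces without boundary. Building on Ben-Zvi, Brochier and Jordan~\cite{BZBJ1,BZBJ2}, they integrate $\Rep_q(G)$ over an oriented surface $\Sigma$ equipped with a bundle $\rho\colon\pi_1(\Sigma)\to\Out(G)$. When $\Sigma$ has a boundary, the result is the category of modules over an explicit algebra, and they prove that this algebra and its invariants quantise a twisted Fock--Rosly Poisson structure~\cite[Theorems 3.5 and 4.4]{KM}.

For a closed surface they describe the category by quantum Hamiltonian reduction, but prove no quantisation theorem. The candidate is the endomorphism algebra of the distinguished object in
\[
\int_{(\Sigma,\rho)}\Rep_q(G),
\]
a twisted skein algebra which we denote by $\Sk(\Sigma,\rho)$. Since it is defined as a quotient, its size is not evident. It could have torsion at special values of $q$, or components which disappear at $q=1$ and which no formal argument detects. On the torus even the classical moment map fails to be flat. We show that there is nevertheless no torsion and no extra component.

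\subparagraph{Summary of results and outline.}
Throughout, $G$ is simply connected and simple. We work over the ring $R$ obtained from $\Q[v^{\pm1}]$, with $v$ a fixed root of $q$, by inverting all cyclotomic polynomials except $v-1$. Our main result, Theorem~\ref{thm:main}, states that for every closed connected $\Sigma$ and every $\rho$:
\begin{itemize}
\item $\Sk_R(\Sigma,\rho)$ is flat over $R$, and quantises the twisted character variety with the Poisson structure induced by the twisted Fock--Rosly bracket;
\item its specialisations at $v=1$ and at every $v$ which is not a root of unity, algebraic or transcendental, are Noetherian domains.
\end{itemize}

Section~\ref{sec:setup} contains the definitions and some finiteness properties. In Section~\ref{sec:torus} we compute the algebra of the torus. There $\rho$ is described by a single diagram automorphism $\kappa$, and Theorem~\ref{thm:torus} gives an isomorphism
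\[
\Sk_R(T^2,\rho)\;\cong\;R_q[\Lambda_\kappa\oplus\Lambda^\kappa]^{W^\kappa}.
\]
On the right is a quantum torus built from the coinvariants and invariants of $\kappa$ in the weight lattice, and $W^\kappa$ is the fixed subgroup of the Weyl group. The map is restriction to the maximal torus. We construct a left inverse by inducing from the Borel subgroup and taking traces of perfect complexes.

Section~\ref{sec:higher} treats genus at least two. We reduce to finite fields in which $v$ has prime order $\ell$. The Hamiltonian reduction then becomes a coherent sheaf on the classical space of twisted bundles, and commutative algebra gives flatness. Comparing two different primes $\ell$ rules out zero divisors.

\subparagraph{Relation to earlier work.}
The results for closed surfaces known to us concern trivial $\rho$. For $SL_2$ the torus was computed by Frohman and Gelca~\cite{FG}, and Przytycki and Sikora~\cite{PS} proved the absence of zero divisors. Gunningham, Jordan and Vazirani computed the torus for $SL_N$ and $GL_N$ by Schur--Weyl duality, and conjectured the answer in all types~\cite[Section 1.5]{GJV}; see also Wen~\cite{Wen}. At $q=1$ and $\kappa=1$, Theorem~\ref{thm:torus} is the restriction theorem for the commuting scheme which Li, Nadler and Yun~\cite{LNY} obtained through Langlands duality. We do not use their result.

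The question of zero divisors for closed surfaces and general $G$ is left open in~\cite{BFR}. The recent preprint~\cite{Div} studies closed surfaces at roots of unity. We know it only in part, and make no priority claim for consequences it may have in genus at least two when $\rho$ is trivial and $q$ is transcendental.

Several ideas in the proofs are borrowed. Proposition~\ref{prp:ind} is the case, away from roots of unity, of a formula conjectured by Tanisaki~\cite{Ta}; for generic $q$ compare~\cite{BK}. The leading-term argument in its proof follows Etingof--Kirillov~\cite{EK} and Balagovi\'c~\cite{Ba}. Our use of functoriality of traces is in the spirit of~\cite{BZN}. Quantum Frobenius was applied to character varieties in~\cite{GaJS}, and comparing multiplicities with ranks in positive characteristic is familiar from $D$-modules~\cite{Bi}.

\section{Setup}\label{sec:setup}

\subsection{Quantum groups and diagram automorphisms}

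We take $G$ split and pinned over $\Z$, with torus $T$, Borel subgroup $B$, Weyl group $W$, weight lattice $\Lambda$, simple roots $\alpha_i$ and fundamental weights $\omega_i$. Put
\[
d=\dim G,\qquad Q^+=\sum_i\Z_{\geq0}\alpha_i,\qquad \hgt\lambda=\sum_{\alpha>0}\langle\lambda,\alpha^\vee\rangle .
\]
Short roots have $(\alpha,\alpha)=2$. Choose $n_0\ge1$ with $n_0(\Lambda,\Lambda)\subset\Z$, and set $q=v^{n_0}$ and $\Z_v=\Z[v^{\pm1}]$. The ring $R$ of the introduction is a principal ideal domain. A field is \emph{admissible} if it is an $R$-algebra. This means that it has characteristic zero, and that $v$ is either $1$ or not a root of unity.

For a $\Z_v$-algebra $k$, let $\Oa_k$ be the base change of Lusztig's integral quantised coordinate algebra~\cite[Chapter 29]{Lu1}, and let $\Rep_q(G)$ be its category of comodules. The braiding has the form
\begin{equation}\label{eq:R}
\sigma_{X,Y}(x\otimes y)=q^{(\wt x,\wt y)}\,y\otimes x+\cdots .
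\end{equation}
In each omitted term the generators $E_i$ raise the weight of $x$ by some $0\neq\beta\in Q^+$, and the $F_i$ lower that of $y$ by $\beta$. The inverse of $\sigma_{X,Y}$ has the same shape. The group $\Out(G)$ acts by diagram automorphisms. It preserves $\hgt$, the braiding and the balancing~\cite[Section 2.3]{KM}.

Over $R$ the Peter--Weyl decomposition $\Oa_R=\bigoplus_\lambda V_\lambda^\vee\otimes V_\lambda$ holds. Thus, over $R$-algebras, the invariants of a comodule form a functorial direct summand and commute with base change.

\subsection{The algebra of a closed surface}\label{sec:algebra}

Let $\Sigma$ be closed, connected and oriented of genus $g$, and let $\Sigma_o$ be the complement of a disk. Use the standard gluing pattern $P$ of $\Sigma_o$, labelled by the holonomies $\kappa_1,\dots,\kappa_{2g}$ of $\rho$. We write $A_k$ for the algebra $a_P^{\kappa_1,\dots,\kappa_{2g}}$ of~\cite[Section 3.2]{KM} and $F_k$ for the reflection equation algebra. Let $\mu\colon F_k\to A_k$ be the quantum moment map~\cite[Section 3.4.3]{KM}. We need the following descriptions, which also show that these objects are defined over $\Z_v$.

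As a module, $A_k=\Oa_k^{\otimes2g}$. Each factor $\int^VV^\vee\boxtimes V$ has two \emph{legs}, one of them twisted by a diagram automorphism, and $P$ orders the $4g$ legs. To multiply, one first applies the shuffle braiding, in which leg $i$ of the first argument crosses leg $j$ of the second by $\sigma$ whenever $i>j$. One then multiplies in each factor, using the product of $\Oa_k$ modified by a braiding on one leg. The algebra $F_k$ is obtained in the same way from one untwisted factor.

The map $\mu$ sends the matrix coefficients of $X$ to the $X$-coloured arc parallel to $\partial\Sigma_o$. It is composed of braidings, dualities and twists. At $v=1$ it is pullback along
\[
m\colon G^{2g}\longrightarrow G,\qquad m(x)=\prod_{i=1}^g[x_{2i-1}\kappa_{2i-1},\,x_{2i}\kappa_{2i}],
\]
the product being formed in $G\rtimes\Out(G)$. Let $\X=m^{-1}(1)$ be the scheme-theoretic fibre.

\begin{definition}
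Put $M_k=A_k\otimes_{F_k}k$, where $F_k$ acts on $k$ by the counit. For an $R$-algebra $k$, let $\Sk_k=\Sk_k(\Sigma,\rho)$ be the space of invariants in $M_k$.
\end{definition}

Invariants in $A_k$ commute with $\mu(F_k)$. Hence $\Sk_k=\Sk_R\otimes_Rk$ is a quotient algebra of $A_k^{\rm inv}$, and it acts faithfully on the left $A_k$-module $M_k$ by right multiplication. At $v=1$ it is $k[\X]^G$, the algebra of functions on the twisted character variety.

Over an admissible field, $M_k$ is the distinguished object of factorisation homology~\cite{BZBJ2,KM}, and $\Sk_k$ is the skein algebra of ribbon graphs in $\Sigma\times[0,1]$. Cutting a $3$-manifold along a surface expresses its skein module as a coend over the skein category of that surface. For these two skein-theoretic facts see~\cite{Co} and~\cite[Section 2]{GJS}. They are proved by cutting and regluing. In the presence of $\rho$, each regluing is composed with a ribbon automorphism, so that labels are acted on by $\rho$ when they cross a cut.

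We will detect torsion as follows. Let $k'$ be a Dedekind domain over $\Z_v$ and $k$ the residue field of a maximal ideal. Tensor a free resolution of the $F_{k'}$-module $k'$ with $A_{k'}$. The universal coefficient theorem gives a surjection
\begin{equation}\label{eq:uct}
\Tor_1^{F_k}(A_k,k)\twoheadrightarrow\Tor_1^{k'}(M_{k'},k).
\end{equation}

\subsection{Leading terms and finiteness}

The next lemma combines Caldero's toric degeneration~\cite{Ca} with a filtration of the kind used in~\cite{BFR}.

\begin{lemma}\label{lma:basis}
Each of the algebras $A$, $F$, $\Oa$ has a $\Z_v$-basis $(b_\gamma)_{\gamma\in\Gamma}$ such that
\[
b_\gamma b_{\gamma'}=(\text{unit})\,b_{\gamma+\gamma'}+\text{lower terms}.
\]
Here $\Gamma$ is a finitely generated submonoid of a lattice. It carries a translation-invariant total order refining an additive map $\deg\colon\Gamma\to\Z_{\ge0}$ with finite fibres.
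\end{lemma}

\begin{proof}
Filter $\Oa$ by the height of highest weights. The associated graded is $\bigoplus_\lambda H_{-w_0\lambda}\otimes H_\lambda$, where $H_\lambda$ is the dual Weyl module~\cite[Chapter 29]{Lu1}. Up to units and the order of the factors, the induced product is the Cartan product $H_\lambda\otimes H_{\lambda'}\to H_{\lambda+\lambda'}$ on each leg. This remains true after inserting a braiding on one leg, since a morphism to $H_{\lambda+\lambda'}$ is determined on the highest weight space.

Fix a reduced word $(i_1,i_2,\dots)$ for $w_0$. The \emph{string} of $0\neq f\in H_\lambda$ is the lexicographically largest $(a_1,a_2,\dots)$ with $\cdots E_{i_2}^{(a_2)}E_{i_1}^{(a_1)}f\neq0$. We use three facts from~\cite{Lit,Ca}. The dual canonical basis elements have distinct strings, and each is sent to the highest weight vector by the corresponding operator. The pairs $(\lambda,\text{string})$ form a finitely generated monoid. Finally, the Cartan product of two basis elements is a unit times the basis element whose string is the sum, plus elements with smaller strings.

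Lift the resulting basis to each factor $\Oa$. Let $\gamma$ record the weights $\lambda_e$ of the factors and the strings of the legs. Order these data first by $\deg=\sum_e\hgt\lambda_e$, then lexicographically by $(\lambda_e)$, then by $-\sum_i i\hgt(\text{weight of leg }i)$, and last lexicographically by the strings. By~\eqref{eq:R}, the non-diagonal terms of the shuffle braiding decrease the third quantity. The claim follows.
\end{proof}

A choice of finitely many generators of an $A_k$-module $N$ gives a filtration $N_{\le t}$, induced by $\deg$.

\begin{corollary}\label{crl:free}
Let $k$ be a Noetherian $\Z_v$-algebra.
\begin{enumerate}
\item The algebras $A_k$, $F_k$ and $\Oa_k$ are left and right Noetherian. If $k$ is an $R$-algebra, so is $\Sk_k$.
\item Let $k$ be a domain and $N$ a finitely generated $A_k$-module. After inverting a non-zero element of $k$, the module $N$ has a $k$-basis adapted to all $N_{\le t}$.
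\end{enumerate}
\end{corollary}

\begin{proof}
The $\Gamma$-graded algebra is generated by finitely many elements commuting up to units, so it is Noetherian, and $\Gamma$ is well ordered. Moreover, $A_k^{\rm inv}$ is a direct summand of $A_k$ as a bimodule over itself. This gives (1).

For (2), write $N=A_k^s/J$. The leading exponents of $J$ form a finitely generated $\Gamma$-set. Invert the leading coefficients of elements of $J$ realising its generators. The basis vectors whose exponents lie outside this set then give the required basis.
\end{proof}

\begin{lemma}\label{lma:pd}
Over an admissible field, the left or right $F_k$-module $k$ has projective dimension at most $d$.
\end{lemma}

\begin{proof}
For $v=1$ this is the smoothness of $G$. Otherwise $F_k$ is the ad-finite part of the simply connected quantised enveloping algebra $U$, compatibly with counits, and $U$ is free over the localisation of $F_k$ at the normal elements $K_{-2\omega_i}$; see~\cite{JL} and~\cite[Chapter 3]{VY}. So $U$ is flat over $F_k$, and $\Tor_j^{F_k}(Y,k)=\Tor_j^U(Y\otimes_{F_k}U,k)$. This vanishes for $j>d$, because $U$ degenerates to a localised skew polynomial ring in $d$ variables~\cite{DK}. As $F_k$ is Noetherian, this bounds the projective dimension.
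\end{proof}

\section{Computation on the torus}\label{sec:torus}

Unless stated otherwise, $k$ is an algebraically closed admissible field in this section. We put $S=k[\Lambda]$, with basis $(x^\eta)$, and $Z=S^W$, the algebra of characters.

\subsection{The annulus category and its Borel version}

Let $H$ be $G$, $B$ or a minimal parabolic subgroup $P_i$. Let $\Oa_H$ be the corresponding Hopf quotient of $\Oa_k$, with antipode $\mathsf s$. We call its comodules $H$-modules. Let $\Za_H$ be the category of $H$-modules $Y$ with a right $\Oa_H$-action such that the coaction satisfies
\begin{equation}\label{eq:YD}
\delta(yh)=y_{(0)}h_{(2)}\otimes\mathsf s^{-1}(h_{(1)})\,y_{(1)}h_{(3)} .
\end{equation}
The forgetful functor to $H$-modules has the exact left adjoint
\[
L_H(Y)=Y\otimes\Oa_H=\int^XX^\vee\otimes Y\otimes X ,
\]
where $X^\vee$ is the dual with coevaluation $k\to X^\vee\otimes X$. In particular it preserves injectives, and $\Ext_{\Za_H}(L_H(Y),-)=\Ext_H(Y,-)$. We regard $\Oa_H=L_H(k)$ as an $H$-module in this way. The weights of $\Oa_B$ lie in $-Q^+$. Its zero weight space is $S$, over which it is free.

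The category $\Za_G$ is the value of factorisation homology on the annulus. It is equivalent to the Drinfeld centre of $\Rep_q(G)$, and to the category of $F_k$-modules in $\Rep_q(G)$~\cite{BZBJ1,BZBJ2}. The objects $L_G(V)$, with $V$ finite-dimensional, are projective generators and form the skein category of the annulus.

The functor $\pi^*=-\otimes_{\Oa_G}\Oa_B\colon\Za_G\to\Za_B$ sends $L_G(V)$ to $L_B(V)$. Let $\pi_*$ be its right adjoint. On underlying comodules, $\mathrm R\pi_*$ is $\mathrm R\Ind_B^G$. A complex in $\Za_G$ is \emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely generated projectives.

\begin{lemma}\label{lma:perfect}
For a finite-dimensional $B$-module $Y$, the complex $\mathrm R\pi_*L_B(Y)$ is perfect.
\end{lemma}

\begin{proof}
View $L_B(Y)$ as an $\Oa_G$-module with a $B$-module structure satisfying~\eqref{eq:YD}. As $\Oa_G$ is Noetherian, it has a resolution by objects $Y_i\otimes\Oa_G$ with $Y_i$ finite-dimensional $B$-modules. The tensor identity gives
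\begin{equation}\label{eq:tensor}
\mathrm R^j\Ind(Y_i\otimes\Oa_G)=L_G(\mathrm R^j\Ind Y_i).
\end{equation}
The modules $\mathrm R^j\Ind Y_i$ are finite-dimensional, and $\mathrm R^j\Ind=0$ for $j>\dim G/B$~\cite{APW}. Hence $\mathrm R\pi_*L_B(Y)$ has bounded, finitely generated cohomology.

It remains to see that $\Za_G$ has finite global dimension. By semisimplicity of $\Rep_q(G)$, a finitely generated object which is projective over $F_k$ is projective. So by Lemma~\ref{lma:pd} the unit of the Drinfeld centre has a projective resolution of length at most $d$. Projectives form a tensor ideal, because $Y'\otimes L_G(V)\cong L_G(Y'\otimes V)$ for $Y'$ in the centre. Tensoring gives such a resolution for every object.
\end{proof}

Let $X$ be a finite-dimensional $H$-module with a half-braiding $\gamma_Y\colon X\otimes Y\to Y\otimes X$. For $Y\in\Za_H$ consider the composite
\[
\langle X\rangle\colon Y\longrightarrow X^\vee\otimes X\otimes Y\xrightarrow{\ \gamma_Y\ }X^\vee\otimes Y\otimes X\xrightarrow{\ \rm act\ }Y .
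\]
It commutes with the action of the matrix coefficients of any $X'$, since $\gamma_{X'}$ identifies the matrix coefficients of $X\otimes X'$ and $X'\otimes X$. It is therefore an endomorphism of the identity functor of $\Za_H$. We use three instances.
\begin{itemize}
\item The half-braidings $\sigma_{X,-}$ make $\Za_G$ a $Z$-linear category.
\item The character $k_\eta$ of $B$ has the half-braiding $q^{(\eta,\wt)}$. The operators $\langle\eta\rangle y=q^{(\eta,\wt y)}yx^\eta$ make $\Za_B$ an $S$-linear category.
\item For a $G$-module $X$, the map $\sigma_{Y,X}^{-1}$ is defined for all $B$-modules $Y$. This gives a \emph{second action} of $Z$ on $\Za_B$.
\end{itemize}
The non-diagonal terms of~\eqref{eq:R} contribute to $\langle X\rangle$ only matrix coefficients which vanish on $B$. So $\pi^*$ is $Z$-linear for the first two structures, and hence so are $\pi_*$ and $\mathrm R\pi_*$.

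Write $q^\nu\in T(k)$ for the point $x^\eta\mapsto q^{(\eta,\nu)}$. On the generator of $L_B(k_\nu)$, the second action of $X$ is multiplication by $\sum_\eta\dim X[\eta]\,q^{-(\eta,\nu)}x^\eta$. Thus the second action of $z\in Z$ on $L_B(k_\nu)$ is the action of $z(q^{-2\nu}t)\in S$. Comparing $\nu$ with $0$ gives
\begin{equation}\label{eq:casimir}
\bigl(z(q^{-2\nu}t)-z(t)\bigr)\cdot\Ext_B^j(k_\nu,\Oa_B)=0\qquad(z\in Z,\ j\geq0).
\end{equation}

\subsection{Induction from the Borel subgroup}

\begin{proposition}\label{prp:ind}
For every finite-dimensional $G$-module $V$, the $S$-linear extension of the adjunction unit is a quasi-isomorphism
\[
S\otimes_ZL_G(V)\longrightarrow\mathrm R\pi_*\pi^*L_G(V).
\]
\end{proposition}

\begin{proof}
The maps $\sigma_{X^\vee,V}$ identify $L_H(V)$ with $V\otimes\Oa_H$ as an $H$-module. Under this identification $Z$ and $S$ act by left multiplication on $\Oa_H$. By the tensor identity it suffices to show that
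\[
S\otimes_Z\Oa_G\longrightarrow\mathrm R\Ind_B^G\Oa_B
\]
is a quasi-isomorphism.

For $v=1$ this is classical. The map $G\times^BB\to G\times_{T/W}T$ is proper and birational with normal target, and its source is smooth with trivial canonical bundle, so Grauert--Riemenschneider vanishing applies. Assume now that $v$ is not a root of unity. We test against an arbitrary finite-dimensional $G$-module, again called $V$.

\emph{Step 1: rank one.} We claim that
\begin{equation}\label{eq:rankone}
S\otimes_{S^{s_i}}\Oa_{P_i}\cong\mathrm R\Ind_B^{P_i}\Oa_B .
\end{equation}
Let $G_i$ be the Levi factor of $P_i$. Let $(t_{ab})$ be the matrix coefficients of its two-dimensional module with weights $\omega_i,\omega_i-\alpha_i$. The non-zero-divisor $c=t_{21}$ generates the kernel of $\Oa_{G_i}\to\Oa_{B\cap G_i}$. By the PBW theorem, $\Oa_{P_i}$ and $\Oa_B$ are free left modules over these two algebras on a common basis. So the kernel of $\Oa_{P_i}\to\Oa_B$ is the free module $c\,\Oa_{P_i}$.

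The element $c$ spans a $B$-submodule $k_{\alpha_i}$. We have $\mathrm R\Ind_B^{P_i}k=k$ and $\mathrm R\Ind_B^{P_i}k_{\alpha_i}=k[-1]$. The analogue of~\eqref{eq:tensor} shows that the higher induced modules of $\Oa_B$ vanish, and gives an exact sequence of $\Oa_{P_i}$-modules
\[
0\longrightarrow\Oa_{P_i}\longrightarrow\Ind_B^{P_i}\Oa_B\longrightarrow\Oa_{P_i}\longrightarrow0 .
\]
The invariant $x^{\omega_i}$ lifts to the $B$-submodule spanned by $t_{11}$ and $c$. Its image on the right therefore lies in $\mathrm R^1\Ind(kc)=k\cdot1$. This image is non-zero, because invariants of $\Oa_{P_i}$ restrict to $s_i$-invariant functions on $T$. So the middle term is free on $1,x^{\omega_i}$. These elements are also a basis of $S$ over $S^{s_i}$, which proves~\eqref{eq:rankone}.

\emph{Step 2: vanishing.} Let $j>0$. By~\eqref{eq:rankone}, the $S$-module $\Ext^j_B(V,\Oa_B)$ is extended from $S^{s_i}$ for each $i$. Its support in $T(k)$ is thus $W$-stable. Every $W$-orbit contains a point $t$ with $q^{2\beta}t\notin Wt$ for all $0\ne\beta\in Q^+$. Otherwise finiteness of the orbit would give $q^{2\beta}=1$ for some such $\beta$.

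The group $\Ext_B^j(k_\nu,k_\lambda)$ vanishes unless $0\neq\lambda-\nu\in Q^+$. Hence $\Ext^j_B(k_\nu,\Oa_B)$ vanishes unless $0\neq-\nu\in Q^+$. In that case its localisation at $t$ vanishes by~\eqref{eq:casimir}. Filtering $V$ by characters, we see that $t$ is not in the support. So $\Ext_B^j(V,\Oa_B)=0$.

\emph{Step 3: restriction to $T$.} Put
\[
C=\Hom_B(V,\Oa_B),\qquad C_i=\Hom_{P_i}(V,\Oa_{P_i}),\qquad C_G=\Hom_G(V,\Oa_G).
\]
It remains to prove $C=S\otimes_ZC_G$. As $\Oa_B$ is torsion-free over $S$, equation~\eqref{eq:casimir} with $j=0$ shows that its socle has weight zero. So restriction to $T$ embeds $C$ into $V[0]^*\otimes S$.

Recall the standard description of singular vectors in a tensor product. For dominant $\lambda$, an element of $\Hom_G(V,V_\lambda^\vee\otimes V_\lambda)$ restricts to $ux^\lambda$ plus terms which are lower in the dominance order. It is determined by $u$, and $u$ ranges over
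\begin{equation}\label{eq:PRV}
\{u\in V[0]^*: u\circ E_i^{\langle\lambda,\alpha_i^\vee\rangle+1}=0\text{ for all }i\}.
\end{equation}
The same holds for $G_i$, with only the $i$-th condition. In particular $C_G$ embeds into $C$.

We claim that $C_G=\bigcap_iC_i$. Take $f\neq0$ in the intersection, and a term $ux^\lambda$ of $f|_T$ with $\lambda$ maximal. Decompose $f|_{G_i}$ by Peter--Weyl. Among its non-zero components with highest weight in $\lambda+\Z\alpha_i$, the highest has weight $\lambda$, since its leading term cannot cancel. So $\lambda$ is dominant and $u$ lies in~\eqref{eq:PRV}. Subtract the corresponding element of $C_G$. The finite set of dominant weights lying below some exponent of $f|_T$ becomes smaller, and induction proves the claim.

\emph{Step 4: descent.} For sufficiently dominant $\lambda$, all $u$ satisfy~\eqref{eq:PRV}. By leading terms, $C_G$ spans $V[0]^*\otimes\operatorname{Frac}S$, which therefore equals $C\otimes_S\operatorname{Frac}S$. The identity $C=S\otimes_{S^{s_i}}C_i$ from Step 1 defines a semilinear involution $s_i$ of $C$ with fixed space $C_i$. These involutions fix the spanning set $C_G$, so they define an action of $W$. By Step 3, $C^W=C_G$.

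The same identity shows that the Demazure operators $(1-x^{-\alpha_i})^{-1}(1-x^{-\alpha_i}s_i)$ preserve $C$. Their product $\partial$ along a reduced word for $w_0$ maps $C$ into $C^W$. The pairing $(a,b)\mapsto\partial(ab)$ on the free $Z$-module $S$ is perfect~\cite[Proposition 1.6]{KL}. Let $(a_w)$ and $(a_w')$ be dual bases. The formula $f=\sum_wa_w\partial(a_w'f)$ holds on $S\cdot C_G$, and hence on $C$. So $f\mapsto\sum_wa_w\otimes\partial(a_w'f)$ is inverse to $S\otimes_ZC_G\to C$.
\end{proof}

\subsection{Radial parts}

Let $\Sigma=T^2$. The image of $\rho$ is an abelian subgroup of $\Out(G)$, hence cyclic. So we can choose an oriented basis of $\pi_1(T^2)$ with holonomies $1$ and $\kappa$.

Put $\Lambda_\kappa=\Lambda/(1-\kappa)\Lambda$. This is a lattice, since $\kappa$ permutes the $\omega_i$, and it pairs non-degenerately with $\Lambda^\kappa$. The group $W^\kappa$ acts faithfully on both lattices, with the dominant elements as a fundamental domain, and its elements have $\kappa$-fixed representatives in $G$~\cite{St1}. For any $R$-algebra $k$, let $\Da_k=k_q[\Lambda_\kappa\oplus\Lambda^\kappa]$ be the algebra with basis $(e_{\eta,\nu})$ and product
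\[
e_{\eta,\nu}\,e_{\eta',\nu'}=q^{(\eta,\nu')-(\eta',\nu)}e_{\eta+\eta',\nu+\nu'} .
\]
It is a domain, on which $W^\kappa$ acts by permuting the basis.

A \emph{$\kappa$-map} between objects of $\Za_H$ is a linear map $f$ with $f(yh)=f(y)\kappa(h)$ and $\delta f=(f\otimes\kappa)\delta$. Cut the torus along the curve with trivial holonomy. By Section~\ref{sec:algebra}, $\Sk_k$ is spanned by symbols $\tr f$, where $f$ is a $\kappa$-endomorphism of a finitely generated projective object of $\Za_G$. The relations are linearity and $\tr(ff')=\tr(f'f)$, for $f$ a $\kappa$-map and $f'$ a morphism.

Let ${}^\kappa V$ be $V$ with its coaction composed with $\kappa$. By adjunction, a $\kappa$-endomorphism of $L_G(V)$ is a sum of morphisms $\phi\colon X\otimes{}^\kappa V\to V\otimes X$. The trace $[\phi]$ is the graph with one coupon $\phi$ and two edges $X$, $V$ running along the two cycles. Stacking $[\phi]$ on $[\phi']$ gives the class of
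\begin{equation}\label{eq:stack}
(\id\otimes\sigma_{X,V'}\otimes\id)(\phi\otimes\phi')(\id\otimes\sigma_{{}^\kappa V,X'}^{-1}\otimes\id).
\end{equation}

\begin{definition}
Let $\phi_{\eta,\nu}$ be the diagonal block on $X[\eta]\otimes V[\nu]$ of $\phi$ followed by the flip. It vanishes unless $\kappa\nu=\nu$. The \emph{radial part} of $[\phi]$ is
\[
\rad[\phi]=\sum_{\eta,\nu}\operatorname{Tr}(\phi_{\eta,\nu})\,e_{\bar\eta,\nu}\in\Da_k .
\]
\end{definition}

Equivalently, $f$ induces a $k[\Lambda_\kappa]$-linear endomorphism of $L_G(V)\otimes_{\Oa_G}k[\Lambda_\kappa]$, and $\rad(\tr f)$ records the traces of its diagonal blocks on weight spaces. This shows that $\rad$ is well defined.

The map $\rad$ is multiplicative. Indeed, in~\eqref{eq:stack} the morphism $\phi$ preserves the total height of the unprimed factors, and non-diagonal terms of either braiding increase it. So only diagonal terms contribute to the trace, and they give the factor $q^{(\eta,\nu')-(\eta',\nu)}$.

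Let $z\in Z$ act on $\Sk_k$ by $\tr f\mapsto\tr(zf)$, and on $\Da_k$ by left multiplication through $x^\eta\mapsto e_{\bar\eta,0}$. Then $\rad$ is $Z$-linear, because $\pi^*$ is.

\begin{proposition}\label{prp:split}
There is a $Z$-linear map $\ind\colon\Da_k\to\Sk_k$ with $\ind\circ\rad=|W^\kappa|\cdot\id$.
\end{proposition}

\begin{proof}
Alternating sums extend $\tr$ to $\kappa$-endomorphisms of perfect complexes. Like the usual Hattori--Stallings trace, this extension is homotopy invariant and cyclic. It is additive on short exact sequences of complexes with compatible chain endomorphisms.

For $\nu\in\Lambda^\kappa$ and $\eta\in\Lambda$, let $f_{\eta,\nu}$ be the $\kappa$-endomorphism $h\mapsto x^\eta\kappa(h)$ of $L_B(k_\nu)$. Using Lemma~\ref{lma:perfect}, define
\[
\ind(e_{\bar\eta,\nu})=\tr(\mathrm R\pi_*f_{\eta,\nu}).
\]
Cyclicity with respect to left multiplication by $x^{\eta'}$ shows that this depends only on $\bar\eta$. The map $\ind$ is $Z$-linear, since $\langle\eta'\rangle f_{\eta,\nu}=q^{(\eta',\nu)}f_{\eta+\eta',\nu}$ and $\mathrm R\pi_*$ is $Z$-linear.

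Let $f$ be a $\kappa$-endomorphism of $L_G(V)$. We compute $\tr(\mathrm R\pi_*\pi^*f)$ in two ways. First, the weight vectors of height at least $h$ span a $B$-submodule $V_{\ge h}$. As the weights of $\Oa_B$ lie in $-Q^+$, the map $\pi^*f$ preserves each $L_B(V_{\geq h})$. The subquotients are direct sums of objects $L_B(k_\nu)$. The induced maps are matrices over $S$, namely the restrictions of $f$ to $T$. Additivity, applied to compatible injective resolutions, gives
\[
\tr(\mathrm R\pi_*\pi^*f)=\ind(\rad(\tr f)).
\]

Second, Proposition~\ref{prp:ind} identifies $\mathrm R\pi_*\pi^*f$ with $\kappa\otimes f$ on $S\otimes_ZL_G(V)$. By Steinberg~\cite{St2}, $S$ has the $Z$-basis $(x^{\lambda_w})_{w\in W}$, where $\lambda_w=w^{-1}\sum_{w^{-1}\alpha_i<0}\omega_i$. We have $\kappa\lambda_w=\lambda_{\kappa(w)}$. Hence the trace equals $|W^\kappa|\tr f$.
\end{proof}

The formula for $\rad$ defines a map $A_R^{\rm inv}\to\Da_R$. It factors through $\Sk_R$, since it does so over $\overline{\Q(v)}$ and $\Da_R$ is torsion-free.

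\begin{theorem}\label{thm:torus}
The radial part is an isomorphism of algebras
\[
\rad\colon\Sk_R(T^2,\rho)\xrightarrow{\ \cong\ }\Da_R^{W^\kappa}.
\]
Consequently $\Sk_k(T^2,\rho)\cong\Da_k^{W^\kappa}$ for every admissible field $k$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prp:split}, $\rad$ is injective over $\Q(v)$ and modulo every prime element $\varpi$ of $R$. Let $J$ be its kernel and $I$ its image. If $\rad(b)\in\varpi\Da_R$, then $b\in\varpi\Sk_R$. Therefore $\Da_R/I$ is torsion-free, and $J=\varpi J$ for all $\varpi$. The ideal $J$ is torsion and, by Corollary~\ref{crl:free}, finitely generated. So it is killed by some $0\neq r\in R$, and $J=rJ=0$.

Next we show $\Da_R^{W^\kappa}\subset I$. As $\Da_R/I$ is torsion-free, we may work over $k=\overline{\Q(v)}$. Let $I_k$ be the image there, and write $S'=k[\Lambda_\kappa]\subset\Da_k$ and $Z'=S'^{W^\kappa}$. The character of $V_\lambda$ maps to $e_{\bar\lambda,0}$ plus terms of smaller height. So $Z\to Z'$ is onto, and $Z'\subset I_k$.

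For dominant $\lambda\in\Lambda^\kappa$, take $X=k$ and let $\phi\colon{}^\kappa V_\lambda\to V_\lambda$ fix the highest weight vector. This is a linear map of finite order defined over $R$, so its traces on weight spaces do not depend on $v$. At $v=1$ they are $W^\kappa$-invariant. By triangularity, $I_k$ contains every orbit sum $m_\lambda=\sum_{\nu\in W^\kappa\lambda}e_{0,\nu}$.

Let $W_\lambda\subset W^\kappa$ be the stabiliser of $\lambda$. The algebra $\Da_k^{W^\kappa}$ is spanned by the elements
\[
m_\lambda(s)=\sum_{w\in W^\kappa/W_\lambda}w(s)\,e_{0,w\lambda},\qquad s\in S'^{W_\lambda}.
\]
For $z,z'\in Z'$ we have $m_\lambda\bigl(z(t)z'(q^{-2\lambda}t)\bigr)=z\,m_\lambda z'\in I_k$. Comparing coefficients, $w\in W^\kappa$ fixes all the functions $z'(q^{-2\lambda}t)$ exactly when $w\lambda=\lambda$. By Galois theory, these functions span $\operatorname{Frac}S'^{W_\lambda}$ over $\operatorname{Frac}Z'$. So for every $y=m_\lambda(s)$ there is $0\neq z\in Z'$ with $zy\in I_k$. Now $p=|W^\kappa|^{-1}\rad\circ\ind$ is a $Z$-linear projection onto $I_k$. Thus $z(y-py)=0$, and $y=py\in I_k$.

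Finally, at $v=1$ the radial part restricts an invariant function of commuting pairs to $T^\kappa\times T\kappa$. Its image is therefore $W^\kappa$-invariant, which means $I\subset\Da_R^{W^\kappa}+(v-1)\Da_R$. Since $\Da_R/I$ is torsion-free, $I=\Da_R^{W^\kappa}+(v-1)I$. So $I/\Da_R^{W^\kappa}$ is a $(v-1)$-divisible submodule of the free $R$-module $\Da_R/\Da_R^{W^\kappa}$, and it vanishes.
\end{proof}

\begin{example}
Let $G=SL_3$ and $\kappa\neq1$. Then $\Lambda_\kappa=\Z\bar\omega_1$ and $\Lambda^\kappa=\Z(\omega_1+\omega_2)$, the generators pair to $1$, and $W^\kappa=\{\pm1\}$. The twisted $SL_3$-skein algebra of the torus is thus the subalgebra of $R\langle a^{\pm1},b^{\pm1}\rangle/(ab-q^2ba)$ fixed by inverting both generators. This is the algebra found in~\cite{FG} for the Kauffman bracket with parameter $q$.
\end{example}

\section{Quantisation in higher genus}\label{sec:higher}

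Until Theorem~\ref{thm:main} we assume $g\geq2$, and we put $n=(2g-1)d$.

\subsection{The scheme of flat twisted bundles}

For trivial $\rho$ the following is known; see~\cite{Li} for irreducibility.

\begin{lemma}\label{lma:classical}
In characteristic zero and in all sufficiently large characteristics, $\X$ is a geometrically integral local complete intersection of dimension $n$.
\end{lemma}

\begin{proof}
We adapt Frobenius' counting formula. Let $H=G(\mathbb F_s)$, and let $\chi$ be the character of an irreducible unitary representation. The word $m$ is a product of $g$ blocks $\tau_1(x)\tau_2(y)\tau_3(x)^{-1}\tau_4(y)^{-1}$ in independent variables, where the $\tau_i$ are automorphisms of $H$. Apply Schur orthogonality first in $x$ and then in $y$. The average of a block in the representation is either zero or $\chi(1)^{-2}$ times a unitary operator. Expanding the delta function at $1$ in characters gives
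\[
\left|\frac{|\X(\mathbb F_s)|}{|H|^{2g-1}}-1\right|\leq\sum_{\chi\neq1}\chi(1)^{2-2g}.
\]
By Liebeck and Shalev~\cite[Theorem 1.1]{LS}, $\sum_{\chi\ne1}\chi(1)^{-t}\to0$ as $s\to\infty$ whenever $t>2/h$, with $h$ the Coxeter number. This applies to $t=2g-2$.

By Lang--Weil, $\X_{\overline{\mathbb F}_p}$ has dimension $n$ and exactly one component of this dimension. It is locally cut out by $d$ equations, so it has no smaller component. It is thus an irreducible local complete intersection for every $p$, and hence also in characteristic zero.

To prove reducedness in characteristic zero it now suffices to find one smooth point. By Poincar\'e duality, the cokernel of the differential of $m$ at a point of $\X$ is dual to the invariants of $\pi_1(\Sigma)$ in $\operatorname{Lie}G$. Diagram automorphisms fix the principal $SL_2$ pointwise. So a Zariski dense homomorphism $\pi_1(\Sigma)\to SL_2(\mathbb C)$ defines a point of $\X$. The finite index subgroup $\ker\rho$ is still dense in $SL_2$, and the principal $SL_2$ has no invariants in $\operatorname{Lie}G$. This point is therefore smooth. Finally, geometric integrality spreads to almost all characteristics.
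\end{proof}

We have $k[\X]=M_k$ when $v=1$. Apply Corollary~\ref{crl:free} to this module over $\Z$. It follows that, away from finitely many primes, $\X$ is flat over $\Z$ and
\begin{equation}\label{eq:growth}
\dim k[\X]_{\le t}\sim\mathsf e\,t^n\qquad(t\to\infty),
\end{equation}
with a constant $\mathsf e>0$ independent of the field $k$. Fix $p_0\geq3n_0$ such that these statements and Lemma~\ref{lma:classical} hold for all primes greater than $p_0$. We call such primes \emph{large}.

\subsection{Reduction to finite fields}

Let $\ell$ be a large prime, $\mathfrak o=\Z_v/(1+v+\dots+v^{\ell-1})$ the ring of cyclotomic integers, and $k$ an $\mathfrak o$-algebra. Lusztig's quantum Frobenius~\cite[Section 8]{Lu2} gives a central Hopf embedding $\Fr\colon k[G]\to\Oa_k$. On the resulting comodules, weights are multiplied by $\ell$, and $E_i^{(a)}$ acts as the classical $E_i^{(a/\ell)}$ if $\ell\mid a$ and as zero otherwise. For $k=\mathfrak o/(v-1)=\mathbb F_\ell$, the map $\Fr$ is $f\mapsto f^\ell$.

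These comodules braid trivially with all others and have trivial twist, and $\Fr$ commutes with $\Out(G)$. The descriptions in Section~\ref{sec:algebra} therefore show, as in~\cite{GaJS}, that we obtain central embeddings
\[
\Fr\colon k[G]\to F_k,\qquad\Fr\colon k[G^{2g}]\to A_k,\qquad\text{with}\quad\mu\circ\Fr=\Fr\circ\, m^*.
\]
They also show that $A_k=\Oa_k^{\otimes2g}$ as a $k[G^{2g}]$-module. In particular, $M_k$ is a $k[\X]$-module.

The map $\Fr$ multiplies highest weights and strings by $\ell$. So it sends the classical basis element $b_\gamma$ to a unit times $b_{\ell\gamma}$ plus lower terms. As $\Gamma$ is a finite union of sets $\gamma_j+\ell\Gamma$, we obtain
\begin{equation}\label{eq:good}
(A_k)_{\le t}=\sum_j\Fr\bigl(k[G^{2g}]_{\le(t-\deg\gamma_j)/\ell}\bigr)\,b_{\gamma_j}.
\end{equation}
Thus $A_k$ is finite over $k[G^{2g}]$. If $k$ is a field it is also projective, because a Noetherian Hopf algebra is flat over a central Hopf subalgebra~\cite[Theorem 3.3]{Sch}.

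\begin{lemma}\label{lma:finite}
Let $k$ be a finite field of large characteristic in which $v$ has large prime order $\ell$. Suppose that the $F_k$-module $k$ has projective dimension at most $d$. Then:
\begin{enumerate}
\item $\Tor_j^{F_k}(A_k,k)=0$ for $j>0$, and $M_k$ is torsion-free over $k[\X]$;
\item $M_k$ has rank $\ell^n$ over $k[\X]$;
\item an $A_k$-submodule $N\subset M_k$ of rank $r$, filtered by any finite set of generators, satisfies $\dim N_{\le t}\sim r\ell^{-n}\mathsf e\,t^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P_\bullet$ be a resolution of $k$ of length $d$ by finitely generated projectives. Then $A_k\otimes_{F_k}P_\bullet$ is a complex of length $d$ of vector bundles on the smooth variety $G^{2g}$. If $f\in k[G]$ vanishes at $1$, the central element $\Fr f$ acts on $P_\bullet$ by a null-homotopic map. So the homology is supported on $\X$, which has codimension $d$. By the acyclicity lemma of Peskine and Szpiro, the complex is a resolution of $M_k$. Hence every associated prime of $M_k$ has height at most $d$, and so it is the generic point of $\X$.

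(2) We may replace $k$ by its subfield $\mathfrak o/\mathfrak p$. The module $M_{\mathfrak o}$ is a coherent sheaf on $\X_{\mathfrak o}$. By (1) and~\eqref{eq:uct} it has no $\mathfrak p$-torsion. By flatness of $\X$ and Lemma~\ref{lma:classical}, the local ring of $\X_{\mathfrak o}$ at the generic point of the fibre over $\mathfrak p$ is a discrete valuation ring. So $M_{\mathfrak o}$ is free there, and $M_k$ has the same rank as the fibre in characteristic zero.

The same argument applies to the prime $(v-1)$, where $\Tor_1$ vanishes because $\X_{\mathbb F_\ell}$ has codimension $d$. There the module is $\mathbb F_\ell[\X]$, with $f$ acting as $f^\ell$. Its rank is $[\mathbb F_\ell(\X):\mathbb F_\ell(\X)^\ell]=\ell^n$.

(3) By~\eqref{eq:good}, the filtration of $N$ is a good filtration over $k[\X]$, once the degrees in $k[\X]$ are multiplied by $\ell$. Since $N$ is torsion-free, there are injective module maps $k[\X]^r\to N\to k[\X]^r$. They raise degrees by a bounded amount, so the claim follows from~\eqref{eq:growth}.
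\end{proof}

\begin{lemma}\label{lma:primes}
Let $k_0$ be a finitely generated $\Z_v$-algebra which is a domain of characteristic zero, and suppose that $v$ is not a root of unity. For almost all primes $\ell$, the ring $k_0$ has a finite residue field of large characteristic in which $v$ has order $\ell$.
\end{lemma}

\begin{proof}
Invert $p_0!$ and $v-1$. The equation $x+y=1$ has finitely many solutions in units of a finitely generated domain of characteristic zero~\cite{La}. So $1-v^\ell$ is a non-unit for almost all $\ell$. Take a maximal ideal containing it.
\end{proof}

\subsection{Quantisation}

\begin{proposition}\label{prp:higher}
Let $K$ be an admissible field. Then $\Tor_j^{F_K}(A_K,K)=0$ for $j>0$. Moreover, $M_K\neq0$, and every non-zero $A_K$-linear endomorphism of $M_K$ is injective.
\end{proposition}

\begin{proof}
For $v=1$ this follows from Lemma~\ref{lma:classical}. Let $v$ not be a root of unity. By Lemma~\ref{lma:pd}, $K$ has a resolution $P_\bullet$ of length $d$ by finitely generated projective $F_K$-modules. It is defined, as a complex of projectives, over a finitely generated $\Z_v$-subalgebra $k_0\subset K$. After inverting an element of $k_0$ it is a resolution of $k_0$. It then splits over $k_0$, so it remains a resolution under any base change. Thus Lemma~\ref{lma:finite} applies to the residue fields supplied by Lemma~\ref{lma:primes}, even after $k_0$ is enlarged.

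By Corollary~\ref{crl:free} we may assume that the homology modules of $A_{k_0}\otimes_{F_{k_0}}P_\bullet$ are free over $k_0$. Homology then commutes with base change, and its vanishing can be tested at a single residue field. Lemma~\ref{lma:finite} gives the vanishing of the higher $\Tor$ groups, and $M_K\neq0$.

Now let $y\neq0$ be an endomorphism of $M_K$. Enlarge $k_0$ so that $y$ is defined over it. Let $N\subset M_{k_0}$ be its image, filtered by the generator $y(1)$. We may assume that the kernel and cokernel of $y$ are free over $k_0$, and that $N$ has a basis adapted to its filtration.

Let $k$ be a residue field as in Lemma~\ref{lma:primes}, with $\ell$ large. Then $N\otimes k$ is a non-zero submodule of $M_k$, so its rank $r_\ell$ satisfies $0<r_\ell\le\ell^n$. It has the same Hilbert function as $N\otimes K$. Lemma~\ref{lma:finite}(3) gives
\[
\frac{r_\ell}{\ell^n}=\lim_{t\to\infty}\frac{\dim_K(N\otimes K)_{\le t}}{\mathsf e\,t^n}.
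\]
The right hand side does not depend on $\ell$. Using two different primes, we see that it is an integer, and so it equals $1$. Therefore $(\ker y)\otimes k$ is a submodule of $M_k$ of rank zero. It vanishes because $M_k$ is torsion-free. As $\ker y$ is free over $k_0$, it is zero.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be simply connected and simple, let $\Sigma$ be a closed connected oriented surface of any genus, and let $\rho\colon\pi_1(\Sigma)\to\Out(G)$ be any homomorphism.
\begin{enumerate}
\item The algebra $\Sk_R(\Sigma,\rho)$ is a Noetherian domain, flat over $R$.
\item For every admissible field $k$, the specialisation $\Sk_k(\Sigma,\rho)$ is a Noetherian domain.
\item At $v=1$ it specialises to $\Q[\X]^G$. The bracket $[a,b]/(q-1)\bmod(v-1)$ is the Poisson bracket induced on this algebra by the twisted Fock--Rosly bracket on $\Q[G^{2g}]^G$.
\end{enumerate}
\end{theorem}

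\begin{proof}
Noetherianity is Corollary~\ref{crl:free}. For $g=0$ we have $\Sk_R=R$. For $g=1$, parts (1) and (2) follow from Theorem~\ref{thm:torus}.

Let $g\ge2$. By Proposition~\ref{prp:higher} and~\eqref{eq:uct}, $M_R$ has no torsion at any maximal ideal of $R$. So it is flat, and so is its direct summand $\Sk_R$. The non-zero elements of $\Sk_k$ act on $M_k\neq0$ by injective maps, so $\Sk_k$ is a domain. By flatness $\Sk_R$ embeds into $\Sk_{\Q(v)}$, and is a domain as well.

For (3), the surjection $A_R^{\rm inv}\to\Sk_R$ is a map of flat $R$-algebras. At $v=1$ it specialises to the restriction map $\Q[G^{2g}]^G\to\Q[\X]^G$, which therefore intertwines the commutator brackets. On the source this is the twisted Fock--Rosly bracket, by~\cite[Theorem 4.4]{KM} with $q=e^\hbar$ (for trivial $\rho$, by~\cite{BZBJ1}).
\end{proof}

\end{document}
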